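\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}

\begin{document}

\title{The critical time of the interchange process on lattices of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interchange process on $\Z^d$, either with nearest-neighbour edges and $d$ large, or with edges of long but finite range in any fixed dimension $d\ge3$. As the degree $\Delta$ tends to infinity, we show that the density of infinite cycles at time $t$ approaches the survival probability of a Poisson$(\Delta t)$ branching process, uniformly in $t\ge0$. Thus infinite cycles are absent up to time $1/\Delta$ and present at every time after $(1+o(1))/\Delta$. They appear together with the infinite cluster of the associated percolation and fill almost all of it. This is the lattice counterpart of Schramm's theorem on the emergence of giant cycles. The proof combines a determinant identity, an equidistribution property of unions of long cycles, and a Peierls argument.
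\end{abstract}

\section{Introduction and main results}

Let $G$ be a graph on $\Z^d$ from one of the following two families.
\begin{itemize}
\item[(NN)] The nearest-neighbour lattice, with $d\to\infty$.
\item[(SO)] The spread-out lattice, where $x\sim y$ if $0<|x-y|_\infty\le\rho$, with $d\ge3$ fixed and $\rho\to\infty$.
\end{itemize}
Write $\Delta$ for the degree. Let $\sigma_t$ be the interchange process on $G$, in which the particles at the two ends of each edge are swapped at rate one. Let $\theta(t)$ be the probability that the origin lies in an infinite cycle of $\sigma_t$. Finally, let $\zeta(c)$ be the survival probability of a Poisson$(c)$ Galton--Watson tree, that is, the largest root of $1-z=e^{-cz}$.

Our main result determines the limiting density of infinite cycles at all times.

\begin{thm}\label{T:density}
For both families, $\theta(t)\le\zeta(\Delta t)$ for all $t$, and
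\[
\lim_{\Delta\to\infty}\ \sup_{t\ge0}\ \big|\theta(t)-\zeta(\Delta t)\big|=0 .
\]
\end{thm}

The edges used by time $t$ form a percolation configuration, and each cycle lies in one cluster. The density of the infinite cluster is between $\theta(t)$ and $\zeta(\Delta t)$. So only a vanishing density of sites lie in the infinite cluster but in a finite cycle.

It is not known whether $\theta$ is monotone, so infinite cycles could conceivably appear and later disappear. The uniformity in Theorem \ref{T:density} confines any such behaviour to a window of width $o(1/\Delta)$.

\begin{thm}\label{T:threshold}
Fix $\eps>0$. In either family the following holds for all large $\Delta$. For each $t\le1/\Delta$, almost surely all cycles of $\sigma_t$ are finite. For each $t\ge(1+\eps)/\Delta$, almost surely $\sigma_t$ has infinite cycles. In particular, on the nearest-neighbour lattice both $\inf\{t:\theta(t)>0\}$ and $\sup\{t:\theta(t)=0\}$ are $(1+o(1))/(2d)$.
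\end{thm}

T\'oth \cite{Toth} conjectured that the interchange process on $\Z^d$, $d\ge3$, has a transition to a phase with infinite cycles. On the complete graph, Schramm \cite{Schramm} proved that giant cycles appear with the giant component and fill it. Berestycki and Kozma \cite{BK} obtained the time of this transition from an exact character computation, which they presented as the mean-field case of an approach to T\'oth's conjecture. The transition has also been located on trees of large degree \cite{Angel,Hammond,BU} and on the Hamming graph \cite{AKM}.

On Euclidean lattices, the best earlier result we know of is due to Elboim and Sly \cite{ES}. They proved that the nearest-neighbour model has infinite cycles for $d\ge5$ and $t$ sufficiently large, a regime in which a typical edge has been used many times. They also raised the question of a single critical time in high dimension. Theorem \ref{T:threshold} reaches down to the percolation threshold, where a typical \emph{vertex} has been used about once, and answers that question to first order. For spread-out lattices it includes dimensions three and four. Some error term is unavoidable, since on a fixed graph of bounded degree the thresholds for cycles and for percolation differ \cite{Muhlbacher}. We do not prove that the critical time of a fixed graph is unique, and we say nothing about nearest-neighbour lattices of low dimension.

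Here is the plan of the proof. A local analysis shows that the cycle of the origin is fairly long with probability close to $\zeta(\Delta t)$. The difficulty is to show that long cycles are rarely finite. After conditioning on the finite cycles, the probability that a partly explored cycle closes is \emph{exactly} a hitting probability for a random walk in the unexplored region. This comes from the exterior powers of the permutation representation, that is, from the hook representations used in \cite{Bacher,AK}. The conditional formula is due to \cite{OAI}, where it is combined with stable polynomials to treat the quantum Heisenberg ferromagnet at low temperature. In that model each cycle carries the weight two.

The formula helps only if the finite cycles do not disconnect the rest of space. They occupy a proportion $1-\zeta$ of it, which is close to one near the threshold. We overcome this in two steps. First, \emph{every} almost invariant set of sites in long cycles is evenly spread in most places. Second, we use a Peierls argument that only charges bad blocks which can be reached from infinity through good ones. The cost of such blocks can be bounded without any prior knowledge of the other bad blocks.

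\section{Proofs}

\subsection{Preliminaries}

Put $c=\Delta t$. After rescaling time, the swaps form a Poisson process of \emph{links} on $\{\text{edges}\}\times\R/c\Z$ of intensity $1/\Delta$. The second coordinate of a link is its \emph{phase}. For $t\in\R$, let $\pi_t(x)$ be the position at time $t$ of a particle which is at $x$ at time $0$ and crosses every link it meets. The permutation of interest is $\pi=\pi_c$.

The cluster of the origin in the graph of links is dominated by a Poisson$(c)$ tree, so $\theta\le\zeta(c)$. For the lower bound it suffices to consider a sequence of graphs and times along which $c$ converges in $[0,\infty]$. If the limit is at most $1$ there is nothing to prove. \emph{From now on $\lim c\in(1,\infty]$, and $\zeta$ denotes $\lim\zeta(c)>0$.}

In case (NN) set $D=d$ and $\rho=1$. In case (SO) set $D=\lfloor\log\rho\rfloor$. A quantity is \emph{negligible} if it is $O(D^{-A})$ for every $A$. The letters $a,C$ denote positive constants, which may change from line to line but do not vary along the sequence. The norm $\|\cdot\|$ is that of $\ell^2(\Z^d)$. We use the scales
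\[
\ell=\lceil\rho\sqrt c\,\rceil,\qquad N=D^{20},\qquad s=D^{34}.
\]

Let $p$ be the transition matrix of simple random walk on $G$, and let $P_T=e^{T(p-1)}$. We use the following standard estimates. For every $A$ there is a fixed $k$ with $\max p^k\le D^{-A}$ for large $D$. The quantity $T^{3/2}\max P_T$ is negligible, uniformly in $T\ge D/2$. For $\xi\in[-\pi,\pi]^d$,
\begin{equation}\label{E:phat}
1-\hat p(\xi)\ge a\min(1,\rho|\xi|_\infty)^2/d,
\end{equation}
and in case (SO) the same holds for $1-|\hat p(\xi)|$.

For a functional $\Phi$ of a Poisson process, let $\partial_z\Phi$ be the change caused by adding the point $z$. Integrals in $z$ are with respect to the intensity. Then $\operatorname{Var}\Phi\le\E\int(\partial_z\Phi)^2dz$. Moreover \cite{Wu}, if $|\partial_z\Phi|\le\beta$ and $\int(\partial_z\Phi)^2dz\le V$ always, then
\begin{equation}\label{E:Wu}
\P(|\Phi-\E\Phi|>y)\le2\exp\Big(-\frac y{2\beta}\log\Big(1+\frac{\beta y}V\Big)\Big).
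\end{equation}

\subsection{A single cycle}

Call $x$ \emph{long} if its cycle has more than $s$ points. Call it \emph{confined} if $|\pi_t(x)-x|_\infty\le\ell D^2\sqrt s=\ell D^{19}$ for all $|t|\le sc$. Put $\kappa(\xi)=\min(1,\ell|\xi|_\infty)$.

\begin{lemma}\label{L:one}
\textup{(i)} $\P(0\text{ is long})\to\zeta$.

\textup{(ii)} $\P(0\text{ is not confined})$ is negligible.

\textup{(iii)} Uniformly in $\xi$ and $D\le n\le s$, up to a negligible error,
\[
\big|\E\big[e^{\mathrm i\xi\cdot\pi^n(0)};\,0\text{ is long}\big]\big|\le\exp\big(-n\kappa(\xi)^2/D^2\big).
\]
\end{lemma}

\begin{proof}
By time reversal, only positive times matter in (ii). The process $X_t=\pi_t(0)$ is the cyclic-time walk of \cite{Toth,Angel}. Until the cycle closes it evolves as follows. At time $t$ it makes \emph{fresh} jumps, at rate $1/\Delta$, to each neighbour which is not among the positions $X_{t-jc}$, $j\ge1$. It makes a \emph{forced} jump from $x$ to $y$ if it jumped from $y$ to $x$ at one of the times $t-jc$.

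\medskip\noindent\textbf{Case 1:} $c>2D$. We can couple $X$ with a rate one random walk $S$ until the first \emph{coincidence}, meaning a time with $S_t=S_{t-jc}$ for some $j\ge1$. Each process $S_t-S_{t-jc}$ jumps at rate two. Counting its expected number of arrivals at $0$ gives
\begin{equation}\label{E:coinc}
\P(\text{coincidence by time }sc)\le Cs^2c\max P_c=c^{-1/2}\times\text{negligible}.
\end{equation}
The lemma follows from Hoeffding's inequality and \eqref{E:phat}.

\medskip\noindent\textbf{Case 2:} $c\le2D$, family (SO). The \emph{ideal walk} makes fresh jumps at rate one, with independent steps, and treats each endpoint as a new vertex. It returns from a vertex to its parent once it has spent total time $c$ there. It is thus a depth-first search of a Poisson$(c)$ tree. Since $1/\Delta$ is negligible, $X$ agrees with the ideal walk up to time $sc$ outside a negligible event. This gives (i) and (ii). Given the tree and the jump times, $X_{nc}$ is a sum of independent steps. If the search has not ended, their number is at least the number of fresh jumps minus $n$, which exceeds $anc$ outside a negligible event. Now \eqref{E:phat} gives (iii).

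\medskip\noindent\textbf{Case 3:} $c\le2D$, family (NN). Let $\lambda=\lceil d^{1/20}\rceil$ and $\tau=\lceil d^{1/5}\rceil$. A \emph{far contact} is a time $t$ with $|X_t-X_{t'}|_1\le1$ for some $t'\le t-\tau$. Let $\Theta$ be the first time, capped at $sc$, at which the cycle closes, or a far contact occurs, or more than $\lambda$ jumps have been made in an interval $[m,m+1]$ with $m\in\Z$. By translation invariance the number of jumps in such an interval is Poisson$(1)$, so the last possibility is negligible. We first show that a far contact at time $\Theta$ is negligible too.

Before $\Theta$, fresh jumps have rate $1-O(\tau/d)$, and every forced jump recrosses a link found at most $\tau$ earlier. Call a fresh jump a \emph{repeat} if its coordinate was used by a jump in the preceding time $2\tau$. Repeats have rate $O(\tau\lambda/d)$, and $\tau^2\lambda/d\to0$. Fix $c'$ with $1/\lim c<c'<1$. Outside a negligible event, every interval of length $L$ in $[0,\Theta]$ has at least $c'(L-2\lambda)$ fresh jumps, and every interval of length $\tau$ has at most $\lambda$ repeats.

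Take an interval $I\subset[0,\Theta]$ of length between $\tau-1$ and $\tau$. Cut it at the repeats, and consider one piece. Each fresh jump in the piece enters a hyperplane not visited in the preceding time $2\tau$. So the links found in the piece are treated as by the ideal walk. Each is recrossed only after time $c$ has been spent at its far end, and no older link can be crossed while one of them is still outstanding. After time $L$ in the piece, at least $c'(L-2\lambda)-L/c$ of them are outstanding. Hence older links are crossed only during the first $C\lambda$ time units of the piece, so at most $C\lambda^2$ times. Summing over the pieces, at least $a\tau-C\lambda^3$ links are found in $I$ by non-repeats and are not recrossed in $I$. All but $\lambda$ of these are the only jump of $I$ in their coordinate. Thus at least $2\lambda$ fresh jumps of $I$ use distinct coordinates in which the positions at the two ends of $I$ differ.

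Suppose there is a far contact at $\Theta$, with the point $z=X_{t'}$. Apply this to $I=[m,\Theta]$, where $m=\lceil\Theta-\tau\rceil$. The vector $z-X_m$ is known at time $m$ and has at most $C\tau\lambda$ nonzero coordinates. At least $\lambda$ fresh jumps in $[m,m+\tau]$ must use one of them. For given $m$ and $z$ this has negligible probability, and there are polynomially many choices. So far contacts are negligible. In particular, so is closure at a time in $(\tau,sc]$. Up to time $\tau$, the walk agrees with the ideal walk with probability $1-o(1)$. This proves (i).

Let $\tilde X$ follow the same rules as $X$, but using only those $j$ with $jc\le\tau$, and stop it if $\tilde X_{jc}=0$ for such a $j$. We have shown that, with negligible error, we may replace $X$ by $\tilde X$ and ``long'' by ``not stopped''. The law of $\tilde X$ has density
\begin{equation}\label{E:density}
\Delta^{-\#\{\text{fresh jumps}\}}\exp\Big(-\int r_t\,dt\Big)
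\end{equation}
on admissible paths, where $r_t$ is the total fresh rate. The rules at time $t$, including $r_t$, depend only on the path in $[t-\tau,t]$ and are invariant under lattice symmetries.

Fix a coordinate $i$. Call an interval $[2j\tau,2(j+1)\tau]$ \emph{idle} if it has no jump in that coordinate. If two consecutive intervals have no fresh jump in coordinate $i$, the second is idle. So outside a negligible event the gaps between idle intervals are at most $d$. Reflecting coordinate $i$ after an idle interval preserves \eqref{E:density}. Hence the pieces of this coordinate between idle intervals carry independent fair signs. There are at most $sc$ pieces, each of size at most $Cd\lambda$. Hoeffding's maximal inequality gives (ii).

For (iii), choose $i$ with $|\xi_i|=|\xi|_\infty$. Call a multiple $m$ of $10\tau$ in $[10\tau,nc-10\tau]$ \emph{usable} if the following two conditions hold.
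\begin{itemize}
\item There are jumps at times $t_1\in(m,m+\frac13)$ and $t_2\in(m+\frac23,m+1)$, each in a coordinate other than $i$ which is used only once during $[m-\tau,m+\tau+1]$.
\item Between $t_1$ and $t_2$ there is either no jump, or a single jump $+e_i$, which we call \emph{optional}.
\end{itemize}
Given the past, $m$ is usable with probability at least $a$. Indeed, it suffices that the next two fresh jumps occur at suitable times and avoid coordinate $i$, that the tree beyond them is infinite, and that no repeat occurs before $m+\tau+1$. So outside a negligible event there are at least $anc/\tau$ usable times.

Insert or delete an optional jump at a time $t^*$, translating the rest of the path. If $t'\le t^*\le t$ and $t-t'\in[c,\tau]$, the positions at $t'$ and $t$ differ in the coordinate used at $t_1$ or in the one used at $t_2$. Hence the operation preserves admissibility and the set of forced jumps. It also preserves the usable times. It changes $\int r_t\,dt$ by $O(\tau^2/d)$, by an amount depending only on the increments in $[m-\tau,m+\tau+1]$. By \eqref{E:density}, given the path with all optional jumps deleted, these jumps are present independently, with probabilities between $a/d$ and $C/d$. Each multiplies the modulus of the characteristic function by at most $1-a\xi_i^2/d$. This gives (iii).
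\end{proof}

\subsection{Unions of long cycles}

Tile $\Z^d$ by cubes of side $D\ell$, called \emph{cells}, and group these into cubes of $N^d$ cells, called \emph{blocks}. We use only a three-dimensional array of blocks, which we identify with $\Z^3$. For a block $B$, let $B^*$ be the union of the $27$ blocks centred at $B$. Let $B^+$ and $B^{++}$ be the sets of sites within $|\cdot|_\infty$-distance $N\ell$ and $2N\ell$ of $B^*$. Since $d\le D$, we have $|B^{++}|\le C|B|$. For a cell $Q$, the ratio $c^{3/2}/|Q|$ is negligible, and a step of $p$ from a uniform site of $Q$ leaves $Q$ with probability $O(1/D)$.

Let $\cF$ be the set of real functions supported in $B^+$ and bounded by $2$ in absolute value. Put
\[
\Phi_n(\psi)=\sum_{x\text{ long}}\psi(x)\psi(\pi^nx).
\]

\begin{lemma}\label{L:uniform}
There is a fixed $k$ such that, with probability $1-o(1)$,
\begin{equation}\label{E:uniform}
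|\Phi_n(\psi)-\E\Phi_n(\psi)|\le C|B|/s^2
\end{equation}
simultaneously for all $1\le n<s$ and all $\psi\in\cF\cap p^k\cF$.
\end{lemma}

\begin{proof}
We begin with Maurey's sampling argument. Let $P$ be a symmetric stochastic matrix, and suppose that $q=\gamma^{-2}\max P\le\frac12$. Replace each value of $f\in\cF$ independently by an unbiased estimate in $\{0,\pm2/q\}$. With positive probability the result $\tilde f$ has at most $Cq|B|$ nonzero values and $\|P(f-\tilde f)\|\le C\gamma|B|^{1/2}$. So every subset of $\cF$ contains a $C\gamma|B|^{1/2}$-net for the seminorm $\|P\,\cdot\|$, of size at most
\begin{equation}\label{E:net}
\exp\big(Cq\log(1/q)|B|\big).
\end{equation}

For $0\le T\le c/2$, let $\Phi^T$ be the conditional expectation of $\Phi_n$ given the links with phase in $[T,c-T]$. Thus $\Phi^0=\Phi_n$ and $\Phi^{c/2}=\E\Phi_n$. Adding a link changes $\Phi_n(\psi)$ by at most $Cs$. It has no effect unless it touches a trajectory from $B^+$ during the first $s$ periods. By \eqref{E:Wu}, for $T<T'$ with $T'\ge\frac12$, for $\gamma\le1$ and for fixed $\psi\in\cF$,
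\begin{equation}\label{E:step}
\P\big(|\Phi^T(\psi)-\Phi^{T'}(\psi)|>\gamma|B|\big)\le2\exp\big(-a\gamma^2|B|/(s^3T')\big).
\end{equation}

If $c\le2D$ let $T_0=c/2$. Otherwise choose $T_0\in(D/2,D]$ such that $c/T_0$ is a power of two. Apply \eqref{E:step} with $(T,T')=(0,T_0)$ and $\gamma=s^{-2}$, and \eqref{E:net} with $P=p^k$, where $\max p^k\le s^{-13}$. The quadratic forms $\Phi^T$ have norm at most one. A union bound over the net therefore gives $|\Phi^0-\Phi^{T_0}|\le C|B|/s^2$ on $\cF\cap p^k\cF$, outside a negligible event. This finishes the proof when $c\le2D$.

Let $c>2D$ and $T=2^jT_0\le c/2$. Let $\Pi_T$ be the permutation matrix of the links with phase in $[T,c-T]$. Couple each trajectory with one that uses these links, but performs independent random walks at the other phases. The two agree until the first coincidence. Hence
\[
\big|\Phi^T(\psi)-\langle\psi,(P_T\Pi_TP_T)^n\psi\rangle\big|\le e_T\qquad(\psi\in\cF),
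\]
where $e_T$ does not depend on $\psi$, and $\E e_T$ is at most $C|B|$ times \eqref{E:coinc}. There are $O(\log c)$ values of $T$, so $\sum_Te_T\le|B|/s^2$ outside a negligible event. Up to these errors, $\Phi^T(\psi)$ and $\Phi^{2T}(\psi)$ are $C|B|^{1/2}$-Lipschitz functions of $P_T\psi$. Use \eqref{E:net} and \eqref{E:step} with $P=P_T$, $T'=2T$ and $\gamma=T^{-1/10}s^{-2}$. Here $q$ is $T^{-13/10}$ times a negligible quantity, while the exponent in \eqref{E:step} is $aT^{-6/5}s^{-7}|B|$. So outside a negligible event,
\[
|\Phi^T-\Phi^{2T}|\le CT^{-1/10}|B|/s^2+2e_T+2e_{2T}
\]
on $\cF$ for all these $T<c/2$. Now sum over $T$.
\end{proof}

Say that $B$ is \emph{mixing} if $B^{++}$ has at most $|B|/s^4$ unconfined sites, and \eqref{E:uniform} holds, with a larger constant, when the sum $\Phi_n(\psi)$ is restricted to confined sites. This event has probability $1-o(1)$. It depends only on links within distance $3N\ell$ of $B^*$, and it implies \eqref{E:uniform}.

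For $W\subset\Z^d$ write
\[
a_Q(W)=\frac{|W\cap Q|}{|Q|},\qquad \partial W=\#\{x\in B^+:\one_W(x)\ne\one_W(\pi x)\}.
\]
From now on $\eps=D^{-1/(3k)}$. A cell $Q\subset B^*$ is \emph{regular for $W$} if
\begin{itemize}
\item[(R1)] $|a_Q(W)-a_{Q'}(W)|\le\eps$ for all cells $Q'\subset B^*$ adjacent to $Q$;
\item[(R2)] $\sum_{x\in Q}\big(p\one_W(x)-a_Q(W)\big)^2\le\eps^2|Q|$.
\end{itemize}

\begin{lemma}\label{L:regular}
Let $B$ be mixing, and let $W$ be any set of long sites with $\partial W\le|B|/s^3$. Then all but a proportion $D^{-27}$ of the cells of $B^*$ are regular for $W$.
\end{lemma}

\begin{proof}
Let $\varphi=p^k\one_W$, and let $z=je_i$ with $1\le j\le D\ell$. Write $\nabla_zf=f(\cdot+z)-f$, and set
\[
g=\one_{B^*}\nabla_z\varphi,\qquad\psi=p^k\nabla_{-z}g,\qquad\bar\psi=\frac1s\sum_{n<s}\psi\circ\pi^n .
\]
Then $\|g\|^2=\langle\one_W,\psi\rangle$. For $n<s$, at most $n\,\partial W+|B|/s^4$ points $y$ in the support of $\psi$ have $\one_W(\pi^{-n}y)\ne\one_W(y)$. The support of $\bar\psi$ has size at most $C|B|$. Hence
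\[
\|g\|^2\le\langle\one_W,\bar\psi\rangle+C|B|/s^2\le C|B|^{1/2}\|\one_{\rm long}\bar\psi\|+C|B|/s^2 .
\]
Since the set of long sites is invariant, $\|\one_{\rm long}\bar\psi\|^2=s^{-2}\sum_{n,n'}\Phi_{|n-n'|}(\psi)$. We have $|\hat\psi|\le D\kappa|\hat g|$ and $\sum_{n\ge0}e^{-n\kappa^2/D^2}\le CD^2/\kappa^2$. So \eqref{E:uniform}, Parseval's identity and Lemma \ref{L:one}(iii) give
\[
\|\one_{\rm long}\bar\psi\|^2\le CD^4\|g\|^2/s+C|B|/s^2 .
\]
Together these bounds yield $\|g\|^2\le CD^4|B|/s=CD^{-30}|B|$.

The variance of a function on a cube is at most the sum, over the $d$ directions, of its mean variance along lines. Therefore, in all but a proportion $CD^{-28}$ of the cells, $\varphi$ has variance at most $1/D$, and its mean is within $D^{-1/2}$ of its means on the adjacent cells. The mean of $\varphi$ on $Q$ is $a_Q(W)+O(1/D)$, so such a cell satisfies (R1). In such a cell, $f=(\one_W-a_Q(W))\one_Q$ satisfies $\|p^kf\|^2\le C|Q|/D$. The spectral theorem and H\"older's inequality give
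\[
\|pf\|^2\le\|f\|^{2-2/k}\|p^kf\|^{2/k}\le CD^{-1/k}|Q|,
\]
which implies (R2).
\end{proof}

\subsection{Conditioning on the finite cycles}

Fix $0<\alpha<\zeta/12$ and put $\eta=\zeta/4$. Choose a constant $t_*\ge1$ with
\begin{equation}\label{E:tstar}
5e^{-\eta t_*}\le(\alpha/20)^5 .
\end{equation}
Constants may now depend on $\alpha$. Let $b=c$ if $c$ stays bounded, and $b=t_*$ if $c\to\infty$. A \emph{window link} is a link with phase in $[0,b]$.

Fix a large finite set $\Lambda$. No estimate below depends on it. A site is \emph{blue} if its cycle is contained in $\Lambda$. Let $R$ be the set of long sites which are not blue, and let $R_t=\pi_t(R)$.

Suppose that we have revealed all links outside the window, and the trajectories during $[0,c]$ of a set $F$ of particles with $F\cup\pi F\subset\Lambda$. The points of $\pi F\setminus F$ are \emph{sources}, and those of $F\setminus\pi F$ are \emph{sinks}. Let $V_t=\Z^d\setminus\pi_t(F)$. A window link of phase $t$ is \emph{free} if both its ends lie in $V_t$. All other links are known.

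Let $Z$ be the random walk in $V_t$ which crosses every known link it meets and, during the window, jumps at rate $1/\Delta$ to each neighbour in $V_t$. It uses new randomness in every period. It stops when, at a positive multiple of $c$, it is at a sink or outside $\Lambda$. For $t\in[0,c]$ and $x\in V_t$, let $u_t(x)$ be the probability that $Z$, started from $x$ at time $t$, stops at a sink. Set $u_t=0$ off $V_t$, and $v=u_c$. Thus $v=1$ on sinks, $v=0$ off $\Lambda$, and $v=u_0$ on $I=\Lambda\setminus(F\cup\pi F)$. Put
\[
g_t(x)=\one_{V_t}(x)\sum_{y\in V_t}p(x,y)\,|u_t(y)-u_t(x)| .
\]
The first part of the next lemma is the formula of \cite{OAI}, in our setting.

\begin{lemma}\label{L:det}
Let the free links be Poisson, conditioned on the event $\mathcal V$ that $\pi$ has no cycle inside $\Lambda\setminus F$. Then the orbit of a source $y$ reaches a sink before leaving $\Lambda$ with probability $u_0(y)$. Moreover,
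\begin{equation}\label{E:energy}
\int_0^b\|g_t\|^2dt+\sum_{x\notin\Lambda}u_0(x)^2\le\#\{\text{sinks}\}.
\end{equation}
\end{lemma}

\begin{proof}
First let the free links be unconditioned. Let $\Pi_{xy}=\one_{\{\pi x=y\}}$ for $x\in V_0$ and $y\in V_c$. Then $\Gamma=\E\Pi$ is the one-period kernel of $Z$. A transposition differs from the identity by a matrix of rank one. So on each exterior power, the generator of the interchange process equals that of independent walks. Consequently each finite minor of $\Pi$ has as its mean the corresponding minor of $\Gamma$.

For a source $y$ and a sink $z$,
\[
\det(1-\Pi_{II})=\one_{\mathcal V},\qquad
\det\begin{pmatrix}\Pi_{yz}&-\Pi_{yI}\\ \Pi_{Iz}&1-\Pi_{II}\end{pmatrix}
=\one_{\mathcal V}\one_{\{y\text{ reaches }z\text{ through }I\}}.
\]
Indeed, off $\mathcal V$ the rows indexed by a cycle in $I$ sum to zero. On $\mathcal V$ the matrix $\Pi_{II}$ is nilpotent, and we take a Schur complement. Both determinants are linear combinations of minors of $\Pi$. The ratio of their means is therefore $\Gamma_{yz}+\Gamma_{yI}(1-\Gamma_{II})^{-1}\Gamma_{Iz}$. This is the probability that $Z$ stops at $z$.

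The known links preserve $\|u_t\|$. In the window, the backward equation gives
\[
\frac{d}{dt}\|u_t\|^2=\sum_{x,y\in V_t}p(x,y)(u_t(x)-u_t(y))^2\ge\|g_t\|^2 .
\]
Since $u_0=v$ on $I$, we have $\|v\|^2-\|u_0\|^2\le\#\{\text{sinks}\}-\sum_{x\notin\Lambda}u_0(x)^2$. This proves \eqref{E:energy}.
\end{proof}

Let $\cE(B)$ be the left side of \eqref{E:energy} with both sums restricted to $x\in B^{++}$. Then $\sum_B\cE(B)\le C\,\#\{\text{sinks}\}$.

\subsection{Good and bad blocks}

We first collect the local properties we need. In this paragraph and the next, balls and degrees refer to the graph of window links. A \emph{link path} moves forward in time, and may cross or ignore each window link it meets. Given $r,r',n_0$, let $\cN(x)$ be the ball of radius $r$ about $x$. Call $x$ \emph{nice} if
\begin{itemize}
\item every link path of duration $t_*$ from $(x,0)$ stays in $\cN(x)$;
\item the ball of radius $2r$ about $x$ has at most $r'$ sites;
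\item in case $c$ stays bounded and $x$ is long, $\pi^{-n_0}x\notin\cN(x)$.
\end{itemize}
We can choose bounded $r,r',n_0\ge1$, in this order, so that $\P(x\text{ is nice})\ge1-\alpha/8$. For the first two conditions, balls are dominated by those of a Poisson$(b)$ tree, and the expected number of chains of $j$ window links from a site with increasing phases is $b^j/j!$. For the third, at most $r'$ of the first $s$ preimages of a long site can lie in a set of size $r'$. So some $n_0\le\lceil24r'/\alpha\rceil$ fails with probability at most $\alpha/24$.

A cell $Q$ is \emph{standard} if the following hold. At least $(\zeta-\alpha)|Q|$ of its sites are confined and long. At least $(1-\alpha/4)|Q|$ are confined and nice. At most $\eps|Q|$ window links leave it. Finally, $\sum_{x\in Q}\deg(x)^2\le2(b+b^2)|Q|$. By the variance inequality, each of these counts has variance at most $D^Cc|Q|$. So a cell is standard outside a negligible event.

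Let $\delta=s^{-5}$. A window link is \emph{awkward} if its phase is less than $\delta$, or if it shares an end with a link whose phase is within $\delta$ of its own. In case (SO) it is also awkward if its $|\cdot|_\infty$-length exceeds $(1-\delta)\rho$. A block $B$ is \emph{typical} if
\begin{itemize}
\item it is mixing, and it is also mixing for the configuration shifted in time by $t$, for all $t\in[0,b]$ outside a set of measure $\eps'$;
\item all but a proportion $D^{-27}$ of the cells of $B^*$ are standard;
\item at most $|B|/s^4$ awkward links touch $B^{++}$.
\end{itemize}
Here $\eps'\to0$ slowly enough that, by Markov's inequality, $B$ is typical with probability $1-o(1)$. These events have bounded range of dependence in $\Z^3$.

A cell is \emph{dirty} if at least $\alpha|Q|$ of its sites are long and blue, and \emph{clean} otherwise. A \emph{line} of $B$ is a row of $N$ cells of $B$ in one of the $d$ directions. A block is \emph{remote} if $B^*\cap\Lambda=\emptyset$. It is \emph{good} if it is remote, or if it is typical and in each direction at most a proportion $D^{-2}$ of its lines contain a dirty cell. Otherwise it is \emph{bad}. Only finitely many blocks are bad.

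The next two lemmas are deterministic. In both, $F$ is any revealed set consisting of blue sites, so that $R_t\subset V_t$. For $x\in R$ put
\[
\omega(x)=\sup_{0\le t\le c}|u_t(\pi_tx)-v(x)| .
\]

\begin{lemma}\label{L:level}
There is a constant $A\ge24$ with the following property. Suppose $B$ is typical, $0<h\le1$, and $\cE(B)\le h^2|B|D^{-A}$. Then
\begin{equation}\label{E:omega}
\sum_{x\in R\cap B^+}\min(1,\omega(x)/h)\le C|B|/s^4 .
\end{equation}
Moreover, every open interval of length $h$ contains a level $\gamma$ such that $W=\{x\in R:v(x)>\gamma\}$ satisfies
\[
\partial W+\sum_{x\in(R\setminus W)\cap B^*}p\one_W(x)\le|B|/s^3 .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:L1}
\sum_{x\in B^{++}}\Big(\int_0^bg_t(x)\,dt+u_0(x)\one_{\{x\notin\Lambda\}}\Big)\le Ch|B|D^{-A/2}.
\end{equation}
Consider $u_t(\pi_tx)-v(x)$ for $x\in R$. It starts at $u_0(x)\one_{\{x\notin\Lambda\}}$. In the window it varies at speed at most $g_t(\pi_tx)$, and it jumps by $|u_t(y)-u_t(z)|$ on crossing a free link $yz$ of phase $t$. It does not change otherwise. We claim that all but $C|B|/s^4$ of the free links in $B^{++}$ are not awkward and satisfy
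\begin{equation}\label{E:link}
|u_t(y)-u_t(z)|\le D^C\int_{t-\delta}^t\big(g_{t'}(y)+g_{t'}(z)\big)dt' .
\end{equation}

If the link is not awkward, then $y,z\in V_{t'}$ throughout $(t-\delta,t)$. So it is enough to have $|u_{t'}(y)-u_{t'}(z)|\le D^C(g_{t'}(y)+g_{t'}(z))$ for half of these times $t'$. In case (NN) this always holds, as $\Delta=2D$. In case (SO), tile $\Z^d$ by cubes of side $\lfloor\delta\rho\rfloor$. Each site of the cube containing $z$ is adjacent or equal to both $y$ and $z$. Averaging over these sites gives the bound whenever $V_{t'}$ has density at least $\delta^2$ in that cube. At any time, at most $C\delta^2|B|$ sites of $V_{t'}\cap B^{++}$ lie in cubes of lower density. Integrating in time, at most $C\delta|B|$ further links fail. This proves the claim.

At a given site, the intervals in \eqref{E:link} belonging to different links are disjoint. Sum over the confined sites of $R\cap B^+$ and use \eqref{E:L1}. This gives \eqref{E:omega} for $A$ large.

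If $x,y\in R$ have no link with phase below $\delta$, then
\[
|v(x)-v(y)|\le\omega(x)+\omega(y)+\delta^{-1}\int_0^\delta|u_t(x)-u_t(y)|\,dt .
\]
Also $|v(\pi x)-v(x)|\le\omega(x)$. A uniform level in the interval separates two numbers at distance $w$ with probability at most $\min(1,w/h)$. So for a uniform level, the quantity in the last assertion has mean at most $C|B|/s^4$.
\end{proof}

For a good block $B$, let $m(B)$ be a median of $v$ on $R\cap B$, with $m(B)=0$ if $B\cap\Lambda=\emptyset$.

\begin{lemma}\label{L:blocks}
Let $B$ and $B'$ be adjacent blocks, with $B'$ good.

\textup{(a)} If $B$ is good, then $|m(B)-m(B')|^2\le D^A\cE(B')/|B|$.

\textup{(b)} Suppose $B$ is bad and typical. Then there is a mixture $\mu$ of uniform measures on cells of $B\cup B'$, determined by $B$, $B'$ and their dirty cells, with the following properties. It satisfies $\max\mu\le CD^{23}/|B|$, it gives mass $1-o(1)$ to cells which are standard and dirty, and
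\begin{equation}\label{E:dense}
\int_0^b\mu\big(p\one_{R_t}<2\eta\big)\,dt=o(1).
\end{equation}
Finally, for any $F$ with $\cE(B')\le|B|D^{-A-2}$,
\begin{equation}\label{E:low}
\mu(u_t\one_{R_t})\le m(B')+o(1)\qquad(0\le t\le b).
\end{equation}
\end{lemma}

\begin{proof}
In (a), both medians vanish if either block is remote. In (b), the block $B$ contains dirty cells, so $B'$ is not remote. We may thus assume that neither block is remote.

Let $Q_0$ and $Q_1$ be independent uniform cells of $B'$ and $B$. Join them by a \emph{route} of adjacent cells which adjusts one coordinate at a time, beginning with the one in which the blocks differ. The route lies in at most $d+1$ lines, each uniform among the lines of its block and direction. So it meets a given set comprising a proportion $CD^{-27}$ of the cells with probability at most $CDN\cdot D^{-27}=CD^{-6}$. The same holds for a route between two uniform cells of $B'$.

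Let $W$ be empty, or be given by Lemma \ref{L:level} for $B'$. Call a cell $Q$ \emph{exceptional} if it is not standard, or is not regular for $W$, or is not regular for the set of long blue sites, or has $\sum_{x\in(R\setminus W)\cap Q}p\one_W(x)>|Q|/D$. By Lemma \ref{L:regular}, the exceptional cells form a proportion at most $CD^{-27}$ of $B\cup B'$.

Suppose $Q$ is not exceptional, and is clean or adjacent to a clean cell. Then
\[
a_Q(R)\ge\zeta-2\alpha-\eps\ge3\eta,\qquad a_Q(W)\,a_Q(R\setminus W)\le\eps+1/D,
\]
by (R1) and (R2) respectively. So exactly one of $a_Q(W)$ and $a_Q(R\setminus W)$ is at most $C\eps$. Call $Q$ \emph{low} in the first case and \emph{high} in the second. By (R1), adjacent cells of this kind have the same type.

(a) Suppose the inequality fails. Apply Lemma \ref{L:level} to the interval between the two medians. With probability $1-o(1)$ the route has no dirty or exceptional cell, and then $Q_0$ and $Q_1$ have the same type. As they are independent, a proportion $1-o(1)$ of the cells of both blocks have one common type. This contradicts the definition of one of the medians.

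(b) Take the first direction in which more than a proportion $D^{-2}$ of the lines of $B$ contain a dirty cell. Extend the route along the line through $Q_1$ in this direction, to one end and then to the other. Condition on this line containing a dirty cell. Let $\mu$ be the law of a uniform site of the first dirty cell $Q^\dagger$ on the route.

The conditioning has probability at least $D^{-2}$ and is independent of $Q_0$. This gives the bound on $\max\mu$. It also shows that, with conditional probability $1-o(1)$, the cell $Q_0$ is clean and the route has no exceptional cell. In that case $Q^\dagger$ is standard, $a_{Q^\dagger}(R)\ge3\eta$, and $Q^\dagger$ has the same type as $Q_0$.

At most $\eps|Q|$ particles enter a standard cell $Q$ during the window, and as many leave. So $a_{Q^\dagger}(R_t)\ge3\eta-\eps$. Apply Lemma \ref{L:regular} to $R_t$ in the shifted configuration. For $t$ outside a set of measure $\eps'$, the cells which are not regular for $R_t$ have $\mu$-mass $O(D^{-4})$. Now (R2) gives \eqref{E:dense}.

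For \eqref{E:low}, apply Lemma \ref{L:level} to the interval $(m(B'),m(B')+1/D)$. Routes inside $B'$ show, as in (a), that a proportion $1-o(1)$ of its cells have a common type. By the choice of level this type is low. So $Q^\dagger$ is low with probability $1-o(1)$, and $\mu(v\one_R)\le m(B')+o(1)$. By \eqref{E:omega} and the bound on $\max\mu$, we have $\mu(\omega\one_R)=o(1)$. As few particles change cell during the window, \eqref{E:low} follows.
\end{proof}

\subsection{Bad blocks that can be reached from infinity}

Binary trees of bad boxes are a familiar tool in dependent percolation; see for example \cite{Rath}. We need a tree whose leaves are also well connected to infinity through good sites. The three dimensions of our array of blocks are used here. For a function $m$ on the good sites of $\Z^3$, let $E(m)$ be the sum of its squared differences over adjacent good sites.

\begin{lemma}\label{L:tree}
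There are families $\mathfrak T_K$, $K\ge0$, each consisting of at most $C^{2^K}$ subsets of $\Z^3$ of size $2^K$, with the following property. Suppose that finitely many sites are bad, including the origin. Then there are $K$, a set $\cT\in\mathfrak T_K$ of bad sites, and a good neighbour $B'$ of each $B\in\cT$, such that every finitely supported $m$ satisfies
\[
2^{-K}\sum_{B\in\cT}|m(B')|\le C\big(2^{-K}E(m)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take nested tilings of $\Z^3$ by cubes of side $L^j$, where $L$ is a large constant. A cube of level $j\ge1$ is bad if at least two of its $L^3$ children are bad, and good otherwise. Let $m_0=m$. For a good cube $U$ of level $j$, let $m_j(U)$ be the mean of $m_{j-1}$ over its good children. Let $E_j$ be the sum of the squared differences of $m_j$ over adjacent good cubes. We use repeatedly that a box in $\Z^3$ with all sides at least two stays connected when two vertices are removed.

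Let $U,U'$ be adjacent good cubes. Give each of their bad children, of which there are at most two, the value of a good neighbour in $U\cup U'$. These children can be bypassed by paths of bounded length, so the energy in $U\cup U'$ grows by at most an absolute factor. By the Poincar\'e inequality in a $2L\times L\times L$ box, $|m_j(U)-m_j(U')|^2$ is at most $C_0L^2/L^3$ times that energy, with $C_0$ absolute. For $L$ large we obtain $E_j\le8^{-j}E_0$.

Let $K$ be the highest level at which the cube containing the origin is bad. Its parent is good, so it has an adjacent good sibling. These two cubes form the root pair $(U,U')$. All higher cubes containing the origin are good, and $m_j\to0$ along them. Hence
\[
|m_K(U')|\le C\sum_{j\ge K}E_j^{1/2}\le C(8^{-K}E_0)^{1/2}.
\]

Now let $(U,U')$ be any adjacent pair of level $j\ge1$, with $U$ bad and $U'$ good. Among the good children of $U$ and $U'$, take the component containing those of $U'$. It is adjacent to at least two bad children of $U$. Otherwise its outer boundary would have at most two vertices, so it would contain every other child, and $U$ would be good. Choose two such bad children. Pair each with a neighbour $U''$ in the component. Then $|m_{j-1}(U'')-m_j(U')|^2$ is at most $C$ times the energy of $m_{j-1}$ in $U\cup U'$.

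Iterating gives $2^{K-j}$ pairs at level $j$, with distinct bad cubes and hence bounded overlap. Let $\cT$ be the set of bad cubes obtained at level zero. There are at most $(L^3)^{2^{K+1}}$ possibilities for it. By the Cauchy--Schwarz inequality, the step from level $j$ to level $j-1$ changes the mean in question by at most $C(2^{j-K}E_{j-1})^{1/2}\le C2^{-j}(2^{-K}E_0)^{1/2}$. Sum over $j$.
\end{proof}

\subsection{The cost of bad blocks}

Let $M=\lceil|B|D^{-A-3}\rceil$, and fix a rule for the choices in Lemma \ref{L:tree}. Let $B_0$ be the block at the origin.

\begin{lemma}\label{L:cost}
The following holds for large $D$, uniformly in $\Lambda$ and $K$. Let $\cT\in\mathfrak T_K$, and let $\cT'\subset\cT$ have size $J\ge2^{K-1}$. Consider the event that $B_0$ is bad, that Lemma \ref{L:tree} produces $\cT$, and that all blocks of $\cT'$ are typical. Its probability is at most $2^{-MJ}$.
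\end{lemma}

\begin{proof}
On this event, Lemma \ref{L:blocks}(b) gives a measure $\mu_B$ for each $B\in\cT'$. There are at most $6\cdot4^{N^d}\le2^M$ possibilities for each. Fix these measures, and let $\mathcal H$ be the part of the event on which they occur. It suffices to show that $\P(\mathcal H)\le2\cdot10^{-MJ}$. Independently of the links, sample $M$ independent points from each $\mu_B$.

\medskip\noindent\textbf{Step 1: an exploration which rarely succeeds.} Reveal the links outside the window. Reveal the trajectories of
\[
F_0=\{\pi^{-j}x:\ x\text{ a sample point},\ 1\le j\le n_0\},
\]
and abort unless $F_0\cup\pi F_0\subset\Lambda$. Next reveal all cycles contained in $\Lambda\setminus F_0$. Then repeat the following round. Choose the source with the smallest value of $u_0$, computed for the current revealed set $F$. Abort if there is no source or if this value exceeds $5e^{-\eta t_*}$. Otherwise reveal its orbit until it reaches a sink, and abort if it leaves $\Lambda$ first. Each completed round removes one source and one sink.

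The exploration arrives at a given attainable state exactly when the revealed links are as prescribed and $\Lambda\setminus F$ contains no cycle. The first condition does not involve the free links. So at the start of every round, the free links have the conditional law of Lemma \ref{L:det}. Say that the exploration \emph{succeeds} if it completes $\lfloor MJ/4\rfloor$ rounds. By \eqref{E:tstar},
\begin{equation}\label{E:success}
\P(\text{success})\le(\alpha/20)^{MJ}.
\end{equation}

\medskip\noindent\textbf{Step 2: a likely sample.} Fix a configuration in $\mathcal H$, so that only the sample is random. Each $\mu_B$ gives mass at least $\alpha/2$ to sites which are long, blue and nice. Condition on all sample points being of this kind. This event has probability at least $(\alpha/2)^{MJ}$. Put
\[
\nu=\sum_{x\text{ sampled}}\one_{\cN(x)},\qquad\bar\nu=\E\nu,\qquad\bar\mu=\frac1J\sum_{B\in\cT'}\mu_B .
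\]
The expected number of sample points at any site is at most $CMD^{23}/|B|=o(1)$. A site lies in $\cN(x)$ for at most $r'$ nice sites $x$. So $\max\bar\nu=o(1)$.

We shall use the following implication, for functions $\varphi$ with values in $[0,1]$:
\begin{equation}\label{E:transfer}
\bar\mu(\varphi)=o(1)\quad\Longrightarrow\quad\bar\mu(p\varphi)=o(1)\ \text{ and }\ \langle\bar\nu,\varphi\rangle=o(MJ).
\end{equation}
The first conclusion holds because a step of $p$ rarely leaves a cell. For the second, in a standard cell $Q$ at most $\eps|Q|+C(|S\cap Q|\,|Q|)^{1/2}$ sites are joined by a window link to a given set $S$. Apply this $r$ times, starting from $S=\{\varphi>\bar\mu(\varphi)^{1/2}\}$.

Choose a fixed $k'$ with $\max p^{k'}=o(M/|B|)$. Define sets $G_{j,t}$ by
\[
G_{0,t}=\Z^d,\qquad G_{j+1,t}=\{p\one_{R_t\cap G_{j,t}}\ge\eta\}.
\]
A site outside $G_{j+1,t}$ has either $p\one_{R_t}<2\eta$ or $p\one_{G_{j,t}^c}>\eta$. By \eqref{E:dense} and induction, $\int_0^b\bar\mu(G_{j,t}^c)\,dt=o(1)$ for $j\le k'$. Set
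\[
\chi=\int_0^b\big(\one_{G_{1,t}^c}+p\one_{G_{k',t}^c}\big)dt .
\]
Call a sample point $x$ \emph{isolated} if no other sample point lies in $\bigcup_{j=0}^{n_0}\pi^j\cN(x)$. Each sample point is isolated with probability $1-o(1)$. By \eqref{E:transfer}, $\E\langle\nu,\chi\rangle=o(MJ)$. By independence,
\[
\E\|p\nu\|^2\le\|\bar\nu\|^2+CMJ/\Delta,\qquad
\E\|p^{k'+1}(\nu-\bar\nu)\|^2\le CMJ\max p^{k'} .
\]
The function $p^{k'+1}(\nu-\bar\nu)$ is supported on at most $CJ|B|$ sites. By the Markov and Cauchy--Schwarz inequalities, the following holds with conditional probability at least $\frac12$. At least half of the sample points are isolated, and
\begin{equation}\label{E:sample}
\langle\nu,\chi\rangle+\|p\nu\|^2+\|p^{k'+1}(\nu-\bar\nu)\|_1=o(MJ).
\end{equation}

\medskip\noindent\textbf{Step 3: such a sample succeeds.} All revealed particles are blue, so no orbit leaves $\Lambda$. An isolated sample point is a source until it is chosen. So at the start of each of the first $\lfloor MJ/4\rfloor$ rounds, at least $MJ/4$ isolated sources remain. We must show that one of them has $u_0\le5e^{-\eta t_*}$.

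There are at most $MJ$ sinks, so $\sum_B\cE(B)\le CMJ$. By Lemma \ref{L:blocks}(a), $E(m)\le CJ/D^3$. By Lemma \ref{L:tree}, the mean of $m(B')$ over $B\in\cT'$ is $o(1)$. All but a proportion $O(1/D)$ of these $B'$ satisfy $\cE(B')\le|B|D^{-A-2}$. Writing $f_t=u_t\one_{R_t}$, we conclude from \eqref{E:low} that
\begin{equation}\label{E:fsmall}
\bar\mu(f_t)=o(1)\qquad(0\le t\le b).
\end{equation}

On $G_{j+1,t}$ we have $\eta u_t\le p(f_t\one_{G_{j,t}})+g_t$. Iterating,
\begin{equation}\label{E:iterate}
u_t\one_{G_{k',t}}\le\eta^{-k'}\Big(p^{k'}f_t+\sum_{j<k'}p^jg_t\Big).
\end{equation}

Start $Z$ from an isolated source $x$. Until its first random jump it follows a determined link path $Y_t$, which stays in $\cN(x)$ up to time $t_*$. This path is not stopped at a sink by time $t_*$. If $c\to\infty$, this is because $t_*<c$. If $c$ stays bounded, it is because every sink is the image of a sample point under $\pi^{-n_0}$, and $x$ is nice and isolated. The jump rate of $Z$ is at least $\eta$ on $G_{1,t}$. Decomposing according to the first random jump, with subscripts of $u$ and $G$ read modulo $c$,
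\begin{align*}
u_0(x)&\le\exp\Big(-\eta\int_0^{t_*}\one_{G_{1,t}}(Y_t)\,dt\Big)+\int_0^{t_*}pu_t(Y_t)\,dt\\
&\le e^{-\eta t_*}+C\sum_{z\in\cN(x)}\int_0^b\big(\one_{G_{1,t}^c}+pu_t\big)(z)\,dt .
\end{align*}
Sum over the remaining isolated sources and use \eqref{E:iterate}. The terms other than $e^{-\eta t_*}$ add up to at most
\[
C\langle\nu,\chi\rangle+C\int_0^b\langle p^{k'+1}\nu,f_t\rangle\,dt+C\|p\nu\|\int_0^b\|g_t\|\,dt .
\]
The first term is $o(MJ)$ by \eqref{E:sample}. So is the third, by \eqref{E:sample} and \eqref{E:energy}. In the second, \eqref{E:sample} lets us replace $\nu$ by $\bar\nu$, and the result is $o(MJ)$ by \eqref{E:fsmall} and \eqref{E:transfer}. So some source has $u_0\le e^{-\eta t_*}+o(1)$, as required.

We have shown that $\P(\text{success})\ge\frac12(\alpha/2)^{MJ}\P(\mathcal H)$. Comparing with \eqref{E:success} gives $\P(\mathcal H)\le2\cdot10^{-MJ}$.
\end{proof}

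\subsection{Proof of Theorem \ref{T:density}}

Suppose $B_0$ is bad, and let $\cT\in\mathfrak T_K$ be given by Lemma \ref{L:tree}. Either at least half of its blocks are typical, or at least half are not. By the bounded range of dependence, any $J$ given blocks all fail to be typical with probability at most $q^J$, for some $q=o(1)$. Together with Lemma \ref{L:cost}, this gives
\[
\P(B_0\text{ is bad})\le\sum_{K\ge0}(2C)^{2^K}\Big(q^{2^{K-1}}+2^{-M2^{K-1}}\Big)=o(1),
\]
uniformly in $\Lambda$.

In a good block, at most a proportion $D^{-2}$ of the cells are dirty. So the expected proportion of long blue sites in $B_0$ is at most $\alpha+o(1)$. Let $\Lambda$ increase to $\Z^d$. The set of blue sites increases to the union of all finite cycles. By translation invariance,
\[
\P(0\text{ is long and its cycle is finite})\le\alpha+o(1).
\]
Lemma \ref{L:one}(i) now gives $\theta\ge\zeta-\alpha-o(1)$. Since $\alpha$ was arbitrary, $\theta-\zeta(c)\to0$ along every sequence on which $c$ converges in $[0,\infty]$. This proves the uniform convergence. \qed

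\subsection{Proof of Theorem \ref{T:threshold}}

If $t\le1/\Delta$, then $\theta(t)\le\zeta(\Delta t)=0$, so almost surely all cycles are finite. For large $\Delta$, Theorem \ref{T:density} gives $\theta(t)\ge\frac12\zeta(1+\eps)>0$ for all $t\ge(1+\eps)/\Delta$. The existence of an infinite cycle is a translation invariant event, so by ergodicity it then has probability one. \qed

\end{document}
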